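\documentclass{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\declaretheorem[within=section]{theorem}
\declaretheorem[sibling=theorem]{lemma}
\declaretheorem[sibling=theorem]{definition}
\declaretheorem[sibling=theorem]{remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Int}{\mathsf{Int}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}

\title{Refuting Sparsity over Arbitrary Bases,\\ and Polynomial Lower Bounds for Halfplane Range Searching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A set of vectors is sparse over an unknown basis if its matrix factors as $Y=AX$, where $A$ has few columns and the columns of $X$ are sparse. Geometric tests for this property assume that $A$ is well conditioned, since otherwise long columns of $A$ can cancel. We show that no assumption on $A$ is needed when $X$ has small integer entries. Any $d^{1+\Omega(1)}$ unit vectors in $\R^d$ with inner products $d^{-\Omega(1)}$ and effective dimension $\Omega(d)$ are far from every such factorization with $O(d)$ atoms and sparsity $d^{c}$.

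We apply this in two settings. The first is static range searching in the group model, where a query adds and subtracts $t$ out of $s$ stored values. For halfplane queries on $n$ points in the plane we prove that $s\log (2t)=\Omega(n\log n)$, and that $t\ge n^{1/(4C+3)-o(1)}$ when $s=Cn$. For axis-parallel boxes in $\R^D$ and $s=Cn$ we prove $t\ge(\log n)^{(D-1)/(2C+1)-o(1)}$. To our knowledge, these are the first superlogarithmic bounds in this model for ranges of constant description complexity. The earlier polynomial bound of Golovnev, Posobin, Regev and Weinstein uses polygons with a growing number of sides.

The second setting is property testing with linear queries. We give a polynomial-time tester for sparsity over an unknown design matrix that need not satisfy restricted isometry.
\end{abstract}

\section{Introduction}

A property tester looks at a small summary of its input and decides whether the input has a given structure or is far from having it. Barman, Bhattacharyya and Ghoshal \cite{BBG} brought this viewpoint to sparse representations. In their unknown design problem, the input is a matrix $Y\in\R^{d\times p}$ and the summary is a linear sketch $MY$. The question is whether $Y=AX$ for some design matrix $A\in\R^{d\times m}$ and some $X\in\R^{m\times p}$ with $k$-sparse columns. The columns of $A$ are called \emph{atoms}.

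Any such tester needs a reason to reject, that is, a visible feature of $Y$ that rules out all design matrices at once. The feature used in \cite{BBG} is large gaussian width, and it has two limitations. The analysis only concerns matrices $A$ with the restricted isometry property (RIP). Also, $p$ unit vectors have width at most $\sqrt{2\ln p}$, while the threshold for rejection has order $\sqrt{k\log(m/k)}$. So the width rules out nothing unless $p$ is exponential in $k$. In this work we ask what prevents a set of \emph{polynomially many} vectors from being sparse over an \emph{arbitrary} design matrix.

This question arises in two settings.
\begin{enumerate}
\item[(a)] In \emph{range searching}, $n$ points carry weights, and a query asks for the total weight in a range such as a halfplane. A data structure in the group model stores some sums of weights, and answers a query by adding and subtracting a few of them. This is exactly a factorization $Y=AX$: the columns of $Y$ are the indicator vectors of the ranges, and the atoms describe the stored sums. Without subtraction, polynomial lower bounds have been known for over thirty years \cite{Cha89,BCP}. With subtraction, no superlogarithmic bound was known for halfplanes, even for linear space. We prove a polynomial one.

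\item[(b)] In \emph{testing}, RIP is a hypothesis about a matrix that the tester never sees. For integer coefficients, we replace it by a hypothesis about the data alone.
\end{enumerate}

\subsection{Our Results}

For positive integers $m$ and $k$, let
\[
\Int_k^m=\{x\in\Z^m:\|x\|_2^2\le k\}.
\]
Every vector in $\Int_k^m$ is $k$-sparse, and the set contains all $k$-sparse vectors with entries in $\{0,\pm1\}$. Up to scaling, these include the discretized sparse vectors of \cite{BBG}. If $Y$ has unit columns $y_1,\dots,y_p$, its \emph{coherence} is $\max_{i\ne j}|\ip{y_i}{y_j}|$, and its \emph{effective dimension} is $p^2/\sum_{i,j}\ip{y_i}{y_j}^2$. The effective dimension is at most $d$, with equality for tight frames.

\begin{restatable}[Arbitrary Design Matrix]{theorem}{main}\label{thm:main}
Let $Y\in\R^{d\times p}$ have unit columns, coherence at most $\mu$ and effective dimension at least $\nu>0$. Fix $\eps\in(0,1)$ and positive integers $m,k$ such that
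\[
\sigma:=\frac mp+\frac{\mu km}{\nu}<\eps^3 .
\]
Then for every $A\in\R^{d\times m}$ and every $X$ with columns in $\Int_k^m$,
\[
\frac1p\|Y-AX\|_F^2\ \ge\ 1-3\eps-\sqrt{\frac m\nu\cdot\frac{\ln(6k/\eps)}{\ln(\eps^3/\sigma)}} .
\]
\end{restatable}

For example, let $q\ge3$ be prime and $d=q^2$. As in \cite{DeV}, take the normalized indicator vectors of the graphs of all polynomials of degree at most two over $\F_q$. Here $p=d^{3/2}$, and we may take $\mu=2/\sqrt d$ and $\nu=d/2$. If $m=O(d)$, an exact factorization needs $k=d^{\Omega(1)}$. With $k=d^{o(1)}$, no factorization approximates $Y$ noticeably better than the zero matrix does.

We turn to range searching.

\begin{definition}[Group model]\label{def:model}
Fix a finite point set $P$ and a family of ranges. A data structure with $s$ \emph{cells}, \emph{query cost} $t\ge1$ and \emph{error} $\eta$ assigns a vector $x_R\in\Int_t^s$ to each range $R$, so that the following holds. For all weights $w\in\{\pm1\}^P$ there are cell contents $z(w)\in\R^s$ with
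\[
\Big|\ip{x_R}{z(w)}-\sum_{u\in P\cap R}w_u\Big|\le\eta\qquad\text{for every range }R .
\]
The structure is \emph{exact} if $\eta=0$.
\end{definition}

\begin{restatable}[Halfplanes]{theorem}{halfplanes}\label{thm:half}
The following hold for data structures answering halfplane queries, even with error $n^{1/10}$.
\begin{enumerate}
\item[(i)] For all large $n$ there is an explicit set of $n$ points in $\R^2$ on which every structure with $s\ge n$ cells and query cost $t$ satisfies $s\log(2t)=\Omega(n\log n)$.
\item[(ii)] For every constant $C\ge1$ and all large $n$ there is an explicit set of $n$ points in $\R^2$ on which every structure with at most $Cn$ cells has query cost
\[
t\ \ge\ n^{\frac1{4C+3}-o(1)} .
\]
\end{enumerate}
\end{restatable}

The same bounds follow for triangles and discs, and for halfspaces in every higher dimension. Part (i) exceeds every fixed power of $\log n$ as long as $s=o(n\log n/\log\log n)$. For boxes we obtain a power of $\log n$ that grows linearly with the dimension.

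\begin{restatable}[Boxes]{theorem}{boxes}\label{thm:box}
For all constants $C\ge1$ and $D\ge2$ and all large $n$, there is an explicit set of $n$ points in $\R^D$ on which every exact structure for axis-parallel boxes with at most $Cn$ cells has query cost
\[
t\ \ge\ (\log n)^{\frac{D-1}{2C+1}-o(1)} .
\]
\end{restatable}

\begin{remark}[Scope of the model]
The cells may hold real numbers of any size and may depend on the weights in any way. A query that adds or subtracts $t$ distinct cells has cost $t$. A query that uses $t$ cells with integer coefficients of size at most $B$ has cost at most $tB^2$. Thus Theorem~\ref{thm:half}(ii) also bounds the number of cells read whenever $B=n^{o(1)}$. Our results do not cover arbitrary real query coefficients, or the exponentially large ones that repeated doubling can produce.
\end{remark}

Our last result is a tester. As in \cite{BBG}, it observes $MY$ for a random matrix $M$ chosen independently of $Y$, and its query complexity is the number of rows of $M$.

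\begin{restatable}[Testing without RIP]{theorem}{tester}\label{thm:test}
Fix $\alpha,\eps,\delta\in(0,1)$ and positive integers $k,m,p$. For some $\kappa=(2k/\eps)^{O(1/(\alpha\eps^2))}$, there is a tester with query complexity $\kappa\log(2p/\delta)$ and running time $\mathrm{poly}(p,\kappa,\log(2/\delta))$ that has these guarantees on inputs $Y\in\R^{d\times p}$ with unit columns.
\begin{itemize}
\item \textbf{Completeness}: Suppose that $Y$ has effective dimension at least $\alpha m$, and that $\|Y-AX\|_F^2\le\eps p$ for some $A\in\R^{d\times m}$ and some $X$ with columns in $\Int_k^m$. Then the tester accepts with probability at least $1-\delta$.
\item \textbf{Soundness}: Suppose that $\|Y-A'X'\|_F^2>51\eps p$ for every $A'$ with at most $\kappa m$ columns and every real $X'$ with $\kappa$-sparse columns. Then the tester rejects with probability at least $1-\delta$.
\end{itemize}
\end{restatable}

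For constant $\alpha$ and $\eps$, the factor $\kappa$ is polynomial in $k$.

\subsection{Related Work}

\paragraph{Range Searching.}
Halfplane and triangle queries can be answered with $O(n)$ cells and cost $O(\sqrt n)$ \cite{Mat}. In the semigroup model, which forbids subtraction, Chazelle \cite{Cha89} proved that this is optimal for triangles. Br\"onnimann, Chazelle and Pach \cite{BCP} gave polynomial bounds for halfspaces in that model, and Chazelle \cite{Cha90} proved the bound $\Omega((\log n/\log(2s/n))^{D-1})$ for boxes. These arguments need every stored set used by a query to lie inside the query range.

With subtraction, P\u{a}tra\c{s}cu \cite{Pat} proved an $\Omega(\log n/\log\log n)$ bound for planar boxes and near-linear space. Larsen \cite{Lar} obtained polynomial bounds for \emph{dynamic} halfspace searching with bounded coefficients. They concern the product of update and query time, and so do not constrain a static structure whose cells depend on all the weights.

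\paragraph{Polynomial Bounds in the Group Model.}
The closest work is by Golovnev, Posobin, Regev and Weinstein \cite{GPRW}, who proved the first polynomial bound for linear space in the static group model. Their ranges are $n^3$ pseudorandomly constructed convex polygons with a growing number of sides. The idea of exploiting the integrality of the queries, while leaving the cells unrestricted, is theirs. They use a pigeonhole argument to find a $\{0,\pm1\}$ dependency among a number of queries that is a small fraction of $n$, and they construct ranges with no such dependency. Any $n^{1+\Omega(1)}$ halfplanes do have such dependencies, because many of them agree on all but a few points. We therefore need a different obstruction. Ours involves only pairs of ranges, and it also rules out approximate answers.

\paragraph{Linear Data Structures and Rigidity.}
Dvir, Golovnev and Weinstein \cite{DGW} showed that, if queries may use arbitrary field coefficients, then an explicit $\omega(\log^2n)$ bound for linear space would give new constructions of rigid matrices. Removing our restriction on the coefficients would run into this barrier.

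\paragraph{Determinant Arguments.}
Determinants have long been used against linear circuits with bounded coefficients \cite{Mor,Cha98}, where they give bounds of order $n\log n$ on the total size. Our use of them follows L\"uck \cite{Luc}, who observed in work on $L^2$-Betti numbers that an integer matrix of bounded norm has few small nonzero singular values.

\paragraph{Dictionary Learning.}
Bhaskara and Tai \cite{BT} gave greedy bicriteria algorithms for worst-case dictionary learning. Their guarantees depend on the size of the coefficients relative to unit-length atoms, which is unbounded in our setting. Our tester follows their greedy outline, with a new proof that each round makes progress. Sketching algorithms for dictionary learning appear in \cite{DDWY}. The difficulty caused by cancellation among a few atoms is also central to sparse regression with ill-conditioned designs \cite{KKMR}.

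\subsection{Discussion}

Suppose first that the atoms are short. Then each $y_i$ is noticeably correlated with one of its $k$ atoms. If $p$ is much larger than $m$, many columns are correlated with the same atom, and hence with each other. This contradicts incoherence.

Long atoms break this argument. To see how, note that the rows of $AX$ can be any vectors in the row space of $X$. Most rows of $X$ have small support, but a combination with heavy cancellation may look nothing like them. Such combinations come from the small nonzero singular values of $X$, so we need to show that there are few of these.

Integrality says that the nonzero eigenvalues of $X^\top X$ have product at least $1$. This is too weak by itself, because their average can be about $pk/m$, and the whole argument depends on $p/m$ being large. We strengthen it with Edmonds' base packing theorem. After discarding $\eps p$ columns, the remaining columns of $X$ contain about $\eps p/m$ disjoint bases of their span. Each basis has Gram determinant at least $1$, and Minkowski's inequality adds up their contributions. The geometric mean of the eigenvalues is then at least about $\eps p/m$, which is within a factor $O(k/\eps)$ of $pk/m$. It follows that all but a small fraction of $m$ directions are conditioned to within $\mathrm{poly}(k)$. An input of effective dimension $\Omega(m)$ cannot be concentrated in the remaining directions.

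\subsection{Future Work}

\noindent\textbf{Larger space}: Our bounds become trivial at $s=n\log n$. Does halfplane searching need polynomial query cost with $n\,\mathrm{polylog}\,n$ cells?

\medskip\noindent\textbf{The exponent}: The exponent in Theorem~\ref{thm:half} decreases with $C$ and does not match the upper bound $1/2$. Can it be made independent of $C$?

\medskip\noindent\textbf{Real coefficients}: Does some form of Theorem~\ref{thm:main} hold for all $k$-sparse real vectors?

\section{Preliminaries}

We write $\|\cdot\|$ for the Euclidean norm, and $\ip RY=\tr(R^\top Y)$ for matrices. For $Q\subseteq[p]$, the matrix $X_Q$ consists of the columns of $X$ indexed by $Q$. The relation $S\preceq T$ means that $T-S$ is positive semidefinite. We use two classical theorems.

\begin{theorem}[Base packing \cite{Edm}]\label{thm:edmonds}
Let $\Delta$ be a positive integer. Suppose that $|Q\setminus Q'|\ge\Delta\,(\rk X_Q-\rk X_{Q'})$ for every $Q'\subseteq Q$. Then $Q$ has $\Delta$ disjoint subsets, each of which indexes a basis of the column space of $X_Q$.
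\end{theorem}

\begin{theorem}[Minkowski's determinant inequality; see \cite{HJ}]\label{thm:mink}
If $S$ and $T$ are positive semidefinite $r\times r$ matrices, then $\det(S+T)^{1/r}\ge\det(S)^{1/r}+\det(T)^{1/r}$.
\end{theorem}

Effective dimension enters only through the next lemma.

\begin{lemma}\label{lem:lowrank}
Let $Y$ have unit columns and effective dimension at least $\nu$. For every $Q\subseteq[p]$ and every orthogonal projection $\Pi_0$ on $\R^Q$, we have $\|Y_Q\Pi_0\|_F^2\le p\sqrt{\rk(\Pi_0)/\nu}$.
\end{lemma}
\begin{proof}
By Cauchy--Schwarz, $\tr(Y_Q^\top Y_Q\Pi_0)\le\|Y^\top Y\|_F\|\Pi_0\|_F\le(p/\sqrt\nu)\sqrt{\rk\Pi_0}$.
\end{proof}

\subsection{Estimating Inner Products with Linear Queries}

The tester uses the following standard form of the Johnson--Lindenstrauss lemma.

\begin{lemma}[\cite{JL}; see \cite{Woo}]\label{lem:jl}
Fix $N\ge2$ vectors of norm at most $1$, and $\xi,\delta\in(0,1)$. Let $M$ have $q=O(\xi^{-2}\log(N/\delta))$ rows and independent $N(0,1/q)$ entries. With probability at least $1-\delta$, all pairs $u,v$ of these vectors, including $u=v$, satisfy $|\ip{Mu}{Mv}-\ip uv|\le\xi$.
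\end{lemma}

\section{Analysis for an Arbitrary Design Matrix}

All our results rest on one statement about integer matrices, whose proof is in Section~\ref{sec:lemma}.

\begin{lemma}[Conditioning lemma]\label{lem:cond}
Let $X$ have $p$ columns, all in $\Int_k^m$. Let $h>0$ and $\eps,\theta\in(0,1)$, with $\eps p\ge m$. Call a row of $X$ \emph{light} if it has at most $pk/h$ nonzero entries. There is a set $Q\subseteq[p]$ with $|Q|\ge(1-\eps)p$ such that the following holds. Let $\phi_1,\dots,\phi_m\in\R^Q$ be the rows of $X_Q$, and let $\Pi$ be the orthogonal projection onto their span. Then $\Pi=\Pi_0+\Pi_1$ for orthogonal projections $\Pi_0,\Pi_1$ with orthogonal ranges, where
\begin{align}
\rk\Pi_0&\le h+m\,\frac{\ln(6k/\eps)}{\ln(1/\theta)},\label{eq:rank}\\
\Pi_1&\preceq\frac m{\theta pk}\sum_{a\text{ light}}\phi_a\phi_a^\top.\label{eq:dom}
\end{align}
\end{lemma}

We now deduce the first theorem.

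\main*

\begin{proof}
Since $m/p\le\sigma<\eps$, we may apply Lemma~\ref{lem:cond} with $h=\eps^2\nu$ and $\theta=\sigma/\eps^3$. Whatever $A$ is, the rows of $AX_Q$ lie in the range of $\Pi$. Hence
\begin{equation}\label{eq:split}
\|Y-AX\|_F^2\ \ge\ \|Y_Q(I-\Pi)\|_F^2\ \ge\ (1-\eps)p-\|Y_Q\Pi_0\|_F^2-\|Y_Q\Pi_1\|_F^2 .
\end{equation}
By Lemma~\ref{lem:lowrank} and \eqref{eq:rank},
\[
\|Y_Q\Pi_0\|_F^2\le p\left(\eps+\sqrt{\frac m\nu\cdot\frac{\ln(6k/\eps)}{\ln(1/\theta)}}\right).
\]
For a light row $a$, incoherence and Cauchy--Schwarz give
\[
\|Y_Q\phi_a\|^2\le\|\phi_a\|^2+\mu\|\phi_a\|_1^2\le\Big(1+\frac{\mu pk}h\Big)\|\phi_a\|^2 .
\]
Also $\sum_a\|\phi_a\|^2=\|X_Q\|_F^2\le pk$. So \eqref{eq:dom} yields
\[
\|Y_Q\Pi_1\|_F^2=\tr(Y_Q\Pi_1Y_Q^\top)\le\frac m\theta\Big(1+\frac{\mu pk}h\Big)
=\frac p\theta\Big(\frac mp+\frac{\mu km}{\eps^2\nu}\Big)\le\frac{p\sigma}{\theta\eps^2}=\eps p .
\]
Substituting both bounds into \eqref{eq:split} proves the theorem.
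\end{proof}

\section{Analysis for the Range Searching setting}

We first specialize Theorem~\ref{thm:main} to set systems with small intersections.

\begin{lemma}\label{lem:sets}
Let $R_1,\dots,R_p\subseteq P$ have $K$ points each. Suppose that any two of them share at most one point, and that every point lies in at most $L$ of them. Put $\nu=pK/(K+L)$, and let $\eps\in(0,1/8]$. If these ranges have a data structure with $s$ cells, query cost $k$ and error at most $\sqrt{\eps K}$, then
\begin{equation}\label{eq:sets}
\frac s\nu\,\ln\frac{6k}\eps\ \ge\ (1-4\eps)^2\ln\frac{\eps^3}{\sigma'},
\qquad\text{where}\quad\sigma'=\frac s\nu\Big(\frac KL+\frac kK\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $y_i$ be the indicator vector of $R_i$ divided by $\sqrt K$. The coherence is at most $\mu=1/K$. Each range meets at most $KL$ others, so $\sum_j\ip{y_i}{y_j}^2\le1+L/K$. Thus the effective dimension is at least $\nu$.

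Let $X$ have columns $x_{R_i}$, and let $\Pi$ project onto its row space. For each $w\in\{\pm1\}^P$, every entry of $w^\top Y-z(w)^\top X/\sqrt K$ has absolute value at most $\sqrt\eps$. Hence $\|w^\top Y(I-\Pi)\|^2\le\eps p$. Averaging over uniform $w$ gives $\|Y-Y\Pi\|_F^2\le\eps p$. Moreover, $Y\Pi=AX$ for some real matrix $A$.

Take $m=s$ in Theorem~\ref{thm:main}. Since $s/p\le(s/\nu)(K/L)$, we have $\sigma\le\sigma'$. If $\sigma'\ge\eps^3$, the right side of \eqref{eq:sets} is not positive and there is nothing to prove. Otherwise the theorem applies and shows that its square root term is at least $1-4\eps$. This implies \eqref{eq:sets}.
\end{proof}

\subsection{Halfplanes}

\halfplanes*

\begin{proof}
We use a grid of points and lines of the kind introduced by Elekes \cite{Ele}. Given $C\ge1$, set
\[
\tau=\frac1{4C+3},\qquad K=\lfloor n^{(C+1)\tau}\rfloor,\qquad
L=\Big\lfloor\frac n{K^2\ln n}\Big\rfloor,\qquad V=\lfloor n/K\rfloor-KL .
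\]
Let $P$ be the grid $[K]\times[V+KL]$, padded to size $n$ with points $(1,-1),(1,-2),\dots$. Consider the $p=LV$ lines $y=ax+b$ with $a\in[L]$ and $b\in[V]$. Each contains exactly $K$ points of $P$. Two of them share at most one point. Each point lies on at most $L$ of them, one for each slope. Since $3(C+1)\tau-1=-C\tau$, we have
\[
K/L=n^{-C\tau+o(1)},\qquad \nu=KV\cdot\frac L{K+L}=(1-o(1))n .
\]

The weight on the line $y=ax+b$ is the weight of the halfplane $y\le ax+b$ minus that of $y\le ax+b-\frac12$. A structure for halfplanes with cost $t$ and error $n^{1/10}$ therefore gives one for these lines with cost $k=4t$ and error $2n^{1/10}$. Because $(C+1)\tau>1/4$, this error is at most $\sqrt{\eps K}$ for every $\eps\ge1/\ln n$, once $n$ is large. So Lemma~\ref{lem:sets} applies. Furthermore,
\begin{equation}\label{eq:sigma}
\text{if }t\le n^\tau\text{ and }s\le n\ln n,\quad\text{then}\quad\sigma'\le n^{-C\tau+o(1)} .
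\end{equation}

For (ii), we may assume $t\le n^\tau$. With $\eps=1/\ln n$, inequalities \eqref{eq:sets} and \eqref{eq:sigma} give
\[
(C+o(1))\big(\ln t+O(\ln\ln n)\big)\ \ge\ (C\tau-o(1))\ln n .
\]
Hence $t\ge n^{\tau-o(1)}$.

For (i), use the point set for $C=1$. The claim is immediate if $t>n^{1/7}$ or $s>n\ln n$. Otherwise, \eqref{eq:sets} and \eqref{eq:sigma} with $\eps=1/8$ give $(s/n)\ln(192t)\ge(1/28-o(1))\ln n$.
\end{proof}

\subsection{Boxes}

\boxes*

\begin{proof}
We use Faure's nets \cite{Fau} in a large base. Put $H=(\ln n)^{D-1}$ and $\tau=1/(2C+1)$. Let $K$ be a prime between $H^{(C+1)\tau}$ and $2H^{(C+1)\tau}$, so that $K\ge D$ for large $n$. Let $\ell$ be the largest integer with $K^\ell\le\sqrt n$. Then $\ell=\Theta(\ln n/\ln\ln n)$.

For $f\in\F_K[z]$ of degree less than $\ell$ and $i\in[D]$, write $f=\sum_{r<\ell}c_{i,r}(z-i)^r$ with $c_{i,r}\in\{0,\dots,K-1\}$. Map $f$ to the point whose $i$th coordinate is the integer $\sum_rc_{i,r}K^{\ell-1-r}$. This gives $K^\ell$ distinct points.

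A \emph{shape} is a tuple $(j_1,\dots,j_D)$ of nonnegative integers with sum $\ell-1$. Fixing $f$ modulo $\prod_i(z-i)^{j_i}$ is the same as fixing the leading $j_i$ base-$K$ digits of coordinate $i$, for every $i$. So each residue class is cut out by an axis-parallel box, and it has exactly $K$ points. Distinct classes of one shape are disjoint. Classes of different shapes $j,j'$ share at most one point, because the least common multiple of their moduli has degree $\sum_i\max(j_i,j'_i)\ge\ell$. Each point lies in one class of each shape, and the number of shapes is
\[
L=\binom{\ell+D-2}{D-1}=H^{1-o(1)} .
\]

Take $\lfloor n/K^\ell\rfloor$ far-apart translates of this configuration, and pad to $n$ points outside all the boxes. Then $pK=(1-o(1))nL$ and $K/L=H^{-C\tau+o(1)}$, so $\nu=(1-o(1))n$. We may assume $t\le H^\tau$, in which case $\sigma'\le H^{-C\tau+o(1)}$. Lemma~\ref{lem:sets} with $k=t$ and $\eps=1/\ln\ln n$ gives
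\[
(C+o(1))\big(\ln t+o(\ln H)\big)\ \ge\ (C\tau-o(1))\ln H .
\]
Hence $t\ge H^{\tau-o(1)}$.
\end{proof}

\section{Analysis for the Testing setting}

\tester*

If $p<m/\eps$, the tester accepts at once. This is sound, because $Y$ is itself a design matrix with at most $\kappa m$ columns. Assume from now on that $\eps p\ge m$, and set
\[
h=\frac{\alpha\eps^2m}2,\quad
\theta=\Big(\frac{6k}\eps\Big)^{-2/(\alpha\eps^2)},\quad
\beta=\frac{\alpha\eps^4\theta}{6k^2},\quad
\gamma=\frac\beta8,\quad
T=\Big\lceil\frac{32}{\beta^3}\Big\rceil+1 .
\]
The tester keeps residuals $r_1,\dots,r_p$, which form a matrix $R$. It stores them as known linear combinations of the columns of $Y$, so it can compute $MR$ from any sketch $MY$. Write $E=\|R\|_F^2/p$ and $c=\ip RY/p$.

\begin{algorithm}[h]
Observe $M_1Y,\dots,M_TY$ for independent gaussian matrices as in Lemma~\ref{lem:jl}, with $N=2p$, $\xi=\beta/4$ and failure probability $\delta/T$. Set $R=Y$\;
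\For{$u=1,\dots,T$}{
Use $M_u$ to estimate all inner products among the columns of $R$ and $Y$. Let $\hat E,\hat c$ be the resulting estimates of $E,c$\;
\lIf{$\hat E\le50\eps$}{accept}
\eIf{$\hat c\le\hat E/2$}{
Replace every $r_i$ by $(1-\gamma)r_i+\gamma y_i$ (\emph{shrinking step})\;
}{
Say that $j$ \emph{covers} $i$ if the estimate of $\ip{r_i}{r_j}$ has absolute value at least $3\beta/4$\;
Pick an index $\lceil m/\beta\rceil$ times, each time covering as many uncovered indices as possible\;
Simultaneously for all covered $i$, choose a picked $j$ that covers $i$ and replace $r_i$ by $r_i-\zeta\gamma r_j$, where $\zeta$ is the sign of the estimate of $\ip{r_i}{r_j}$ (\emph{covering step})\;
}}
Reject\;
\caption{SparseTest-ArbitraryDesign}
\end{algorithm}

The residuals at the start of round $u$ are independent of $M_u$. Suppose that they have norm at most $1$ and that the estimates of this round are accurate to within $\beta/4$. A shrinking step then keeps all norms at most $1$. In a covering step, each covered $i$ has $\zeta\ip{r_i}{r_j}\ge\beta/2$, so $\|r_i\|^2$ drops by at least
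\begin{equation}\label{eq:drop}
\gamma\beta-\gamma^2\ge\beta^2/16 .
\end{equation}
By induction and Lemma~\ref{lem:jl}, with probability at least $1-\delta$ all estimates are accurate to within $\beta/4\le\eps$ and all residuals have norm at most $1$. We assume this event below. The sketch has $O(T\beta^{-2}\log(2pT/\delta))$ rows, which gives the stated query complexity and running time.

\subsection{Completeness}

Apply Lemma~\ref{lem:cond} to $X$ with the above $h$ and $\theta$. Then $\rk\Pi_0\le\alpha\eps^2m$, so $\|Y_Q\Pi_0\|_F^2\le\eps p$ by Lemma~\ref{lem:lowrank}. Also $\|Y_Q(I-\Pi)\|_F^2\le\|Y-AX\|_F^2\le\eps p$, and at most $\eps p$ columns lie outside $Q$. So $Y$ is within squared distance $3\eps p$ of the matrix $Y_Q\Pi_1$ padded with zero columns. By Cauchy--Schwarz,
\begin{equation}\label{eq:corr}
c\ \le\ \sqrt{3\eps E}+\|R_Q\Pi_1\|_F/\sqrt p .
\end{equation}

We claim that every round that does not accept lowers $E$ by at least $\beta^3/32$. Since $E=1$ at the start, the tester must then accept within $T$ rounds. In such a round $E\ge49\eps$, and there are two cases.

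\medskip\noindent\textbf{Case (i)} (shrinking step). Here $c\le E/2+3\eps/2$. Since $\|y_i-r_i\|\le2$, the value of $E$ drops by at least
\[
2\gamma(E-c)-4\gamma^2\ \ge\ \gamma(46\eps-4\gamma)\ \ge\ \beta^3/32 .
\]

\medskip\noindent\textbf{Case (ii)} (covering step). Here $c\ge E/2-3\eps/2$. As $\sqrt{3\eps E}\le E/4$, inequality \eqref{eq:corr} gives $\|R_Q\Pi_1\|_F^2\ge\eps^2p$.

Let $\Gamma(i)$ be the set of $j$ such that some light row of $X$ is nonzero in both columns $i$ and $j$. Then $|\Gamma(i)|\le N_0:=pk^2/h$. Since $\sum_a|X_{ai}X_{aj}|\le k$ for all $i,j$, inequality \eqref{eq:dom} implies
\[
\eps^2p\ \le\ \frac m{\theta pk}\sum_{a\text{ light}}\|R_Q\phi_a\|^2\ \le\ \frac m{\theta p}\sum_i\sum_{j\in\Gamma(i)}|\ip{r_i}{r_j}| .
\]
So the double sum is at least $\eps^2\theta p^2/m=3\beta pN_0$. It has at most $pN_0$ terms, each at most $1$, so at least $2\beta pN_0$ of them are at least $\beta$. Call $i$ \emph{rich} if $|\ip{r_i}{r_j}|\ge\beta$ for at least $\beta N_0$ indices $j\in\Gamma(i)$. All these $j$ cover $i$. The indices that are not rich account for at most $\beta pN_0$ large terms, so at least $\beta p$ indices are rich.

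While fewer than $\beta p/2$ indices are covered, at least $\beta p/2$ rich ones are uncovered. By averaging, some $j$ then covers at least $(\beta p/2)(\beta N_0/p)\ge(\beta p/2)(\beta/m)$ of them. So at least $\beta p/2$ indices are covered after $\lceil m/\beta\rceil$ picks. By \eqref{eq:drop}, $E$ drops by at least $\beta^3/32$. This proves the claim.

\subsection{Soundness}

Let the atoms of $A'$ be the residuals picked in covering steps, each with its value at the time it was picked. There are at most $T\lceil m/\beta\rceil\le\kappa m$ of them. Initially $y_i-r_i=0$. A shrinking step rescales $y_i-r_i$, and a covering step adds a multiple of at most one atom to it. So $Y-R=A'X'$ throughout, where the columns of $X'$ are $T$-sparse and $T\le\kappa$. If the tester accepts, then $\|Y-A'X'\|_F^2=pE\le51\eps p$. This completes the proof of Theorem~\ref{thm:test}.

\section{Proof of Lemma~\ref{lem:cond}}\label{sec:lemma}

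\noindent\textbf{Packing bases}: Put $\Delta=\lfloor\eps p/m\rfloor$. Since $\eps p\ge m$, we have $\Delta\ge1$ and $\Delta\ge\eps p/(2m)$. Choose $Q\subseteq[p]$ to maximize
\[
|Q|-\Delta\cdot\rk X_Q .
\]
Comparing $Q$ with $[p]$ gives $|Q|\ge p-\Delta m\ge(1-\eps)p$. Comparing $Q$ with its subsets gives the hypothesis of Theorem~\ref{thm:edmonds}. Let $r=\rk X_Q\le m$. If $r=0$, take $\Pi_0=\Pi_1=0$. Otherwise there are $\Delta$ integer matrices $B_1,\dots,B_\Delta$ of size $m\times r$, formed from disjoint sets of columns of $X_Q$, each of which is a basis of the column space $U$ of $X_Q$.

\medskip\noindent\textbf{Lower bound on the determinant}: Let
\[
F=X_Q^\top X_Q=\sum_{a=1}^m\phi_a\phi_a^\top,
\]
and let $\lambda_1,\dots,\lambda_r$ be its nonzero eigenvalues. They are also the eigenvalues of $X_QX_Q^\top$ as an operator on $U$. The operator $B_jB_j^\top$ on $U$ has determinant $\det(B_j^\top B_j)$. This is a positive integer, so it is at least $1$. The operator $X_QX_Q^\top$ is the sum of the $\Delta$ operators $B_jB_j^\top$ and a positive semidefinite remainder. By Theorem~\ref{thm:mink},
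\begin{equation}\label{eq:gm}
(\lambda_1\cdots\lambda_r)^{1/r}\ \ge\ \Delta .
\end{equation}

\medskip\noindent\textbf{Counting small eigenvalues}: Put $\Lambda=pk/m$. Then $\sum_j\lambda_j=\|X_Q\|_F^2\le m\Lambda$ and $\Lambda/\Delta\le2k/\eps$. Let $b$ be the number of $j$ with $\lambda_j<\theta\Lambda$. We bound $\ln(\lambda_j/\Lambda)$ by $\ln\theta$ for these $j$, and by $\lambda_j/\Lambda$ for the others. Together with \eqref{eq:gm}, this gives
\[
-m\ln\frac{2k}\eps\ \le\ r\ln\frac\Delta\Lambda\ \le\ \sum_{j=1}^r\ln\frac{\lambda_j}\Lambda\ \le\ -b\ln\frac1\theta+m .
\]
Since $2e<6$, we obtain
\begin{equation}\label{eq:small}
b\ \le\ m\,\frac{\ln(6k/\eps)}{\ln(1/\theta)} .
\end{equation}

\medskip\noindent\textbf{Removing heavy rows}: The matrix $X$ has at most $pk$ nonzero entries, so at most $h$ of its rows are not light. Let $F'=\sum_{a\text{ light}}\phi_a\phi_a^\top$. The eigenvectors of $F$ with eigenvalue at least $\theta\Lambda$ span a space of dimension $r-b$. Within it, the vectors orthogonal to every $\phi_a$ that is not light form a subspace of dimension at least $r-b-h$. Every $v$ in this subspace satisfies
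\[
v^\top F'v=v^\top Fv\ge\theta\Lambda\|v\|^2 .
\]
By the Courant--Fischer theorem, $F'$ has at least $r-b-h$ eigenvalues that are at least $\theta\Lambda$.

Let $\Pi_1$ project onto the span of all eigenvectors of $F'$ with eigenvalue at least $\theta\Lambda$. Then $\Pi_1\preceq F'/(\theta\Lambda)$, which is \eqref{eq:dom}. The range of $\Pi_1$ lies in the range of $F'$, and hence in that of $\Pi$. So $\Pi_0=\Pi-\Pi_1$ is an orthogonal projection of rank at most $b+h$, with range orthogonal to that of $\Pi_1$. Now \eqref{eq:rank} follows from \eqref{eq:small}. \qed

\end{document}
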